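\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rema}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

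\title[Closed almost complex surfaces in NK $6$-manifolds]
{On the existence of closed almost complex surfaces in compact nearly K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact $6$-dimensional strict nearly K\"ahler manifold contains infinitely many closed immersed almost complex surfaces, that is, closed pseudoholomorphic curves. They can be chosen so that their tangent planes become equidistributed among all complex tangent lines. No symmetry or genericity is assumed. As a consequence, closed almost complex surfaces are dense in every compact strict nearly K\"ahler manifold, of any dimension.
\end{abstract}

\subjclass[2020]{53C15, 53C38, 53C42, 32Q65}
\keywords{Nearly K\"ahler manifold, almost complex surface, pseudoholomorphic curve, associative cone, equidistribution}

\maketitle

\section{Introduction}

An almost Hermitian manifold $(M,g,J)$ with Levi-Civita connection $\tilde\nabla$ is called nearly K\"ahler (NK for short) if $(\tilde\nabla_XJ)X=0$ for all $X$. It is strict if $\tilde\nabla_XJ\neq0$ whenever $X\ne0$. The structure theory begun by Gray \cite{Gr} has led to the following result, which singles out dimension six.

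\begin{theo}[\cite{Nag1,Nag2,But}]\label{thm:1.1}
A compact strict NK manifold has finite fundamental group. Its universal cover is a product of strict NK manifolds, each of which is $6$-dimensional, or a $3$-symmetric space with its canonical almost complex structure, or the twistor space of a positive quaternion-K\"ahler manifold.
\end{theo}

The simply connected homogeneous examples in dimension six are $\Sp^6$, $\Sp^3\times\Sp^3$, $\C P^3$ and the flag manifold \cite{But}. Foscolo and Haskins \cite{F-H} found two inhomogeneous ones. Recently Zhou \cite{Zh} constructed infinitely many on $\Sp^2\times\Sp^4$, and outlined further examples, some with finite isometry group.

A strict NK $6$-manifold has two distinguished classes of minimal submanifolds: the Lagrangian submanifolds, and the almost complex surfaces, whose tangent planes are $J$-invariant. Both have been studied mainly in the four homogeneous spaces, where the curvature tensor is explicit. For instance, Hu and Zhang \cite{H-Z} classified the $J$-isotropic Lagrangian submanifolds of $\Sp^3\times\Sp^3$. They also proved that isotropic Lagrangian submanifolds of any strict NK $6$-manifold are totally geodesic. Behind general statements of this kind lies a more basic question: does an arbitrary compact strict NK $6$-manifold have any closed submanifold in these classes?

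For almost complex surfaces, many examples are known in $\Sp^6$ \cite{Br1,B-V-W}, in $\Sp^3\times\Sp^3$ \cite{B-D-D-V} and in the two twistor spaces \cite{E-S,Xu,As}. In the inhomogeneous case, the examples known to us come from symmetries, as orbits or fixed point sets. Verbitsky \cite{Ve} proved in general that each component of the moduli space of closed almost complex surfaces is compact, but this does not show that the moduli space is non-empty. The equation has index zero and $J$ is tamed by no symplectic form, so Gromov--Witten theory does not apply. We refer to the introduction of \cite{As} for the state of the general theory.

The purpose of this paper is to settle the existence question for almost complex surfaces. Let $\mathbb P(TM)$ be the bundle of complex tangent lines, with its natural probability measure.

\begin{theorem*}
Let $M$ be a compact connected $6$-dimensional strict NK manifold. Then there is a sequence of smooth almost complex immersions $u_k:C_k\to M$ of closed connected surfaces, each injective outside a finite set, such that:
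\begin{enumerate}
\item[(1)] for every continuous function $\phi$ on $\mathbb P(TM)$,
$$
\lim_{k\to\infty}\frac1{\operatorname{Area}(C_k)}\int_{C_k}\phi\big(du_k(TC_k)\big)=\int_{\mathbb P(TM)}\phi\,;
$$
\item[(2)] $\operatorname{Area}(C_k)\to\infty$ and $\operatorname{genus}(C_k)/\operatorname{Area}(C_k)\to\infty$.
\end{enumerate}
\end{theorem*}

Together with Theorem \ref{thm:1.1}, this gives a statement in all dimensions.

\begin{theo}\label{thm:1.2}
In every compact strict NK manifold, the union of the closed immersed almost complex surfaces is dense.
\end{theo}

\begin{rema}
After rescaling, the cone over a strict NK $6$-manifold carries a torsion-free $G_2$-structure, and cones over almost complex surfaces are associative. Hence every $G_2$-cone with smooth compact link contains infinitely many associative cones, and their union is dense.
\end{rema}

\begin{rema}
Verbitsky \cite{Ve} asked how the genus and the area of such surfaces are related. By (2), in no compact strict NK $6$-manifold is the genus bounded by a linear function of the area. We do not claim that the $C_k$ are embedded, and we do not settle the existence question for Lagrangian submanifolds.
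\end{rema}

At a small scale $r$, our surfaces resemble a periodic holomorphic curve in a complex $2$-plane $H\subset TM$, and $H$ drifts slowly along the surface. For such a surface, the Nijenhuis tensor allows us to eliminate one of the two normal components from the linearized equation. What remains is a Laplace operator. We invert it by making the surface highly connected.

Several ideas come from elsewhere. The view of a closed positive current, here $\omega^2$, as a diffuse surface is Sullivan's \cite{Su}. The approximation of volume preserving maps by permutations is due to Lax \cite{La}, and Kahn and Markovic \cite{K-M} assembled closed surfaces by matching evenly distributed pieces. Lemma \ref{lem:5.1} is a discrete form of fragmentation (cf.\ \cite{Fa}). Commutators are used as in the Solovay--Kitaev argument \cite{Ki}. The removal of a cokernel by a conservation law is familiar from gluing constructions (cf.\ \cite{Ka}).

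Section 2 collects the structure equations and introduces an auxiliary bundle $\cP$ over $M$. Section 3 deduces Theorem \ref{thm:1.2} from the Main Theorem. In section 4 we construct an almost flat connection over a Riemann surface, with fibre $\cP$, whose horizontal planes project to complex lines. In section 5 we approximate its holonomy by a finite action and obtain closed approximate solutions. Section 6 treats the linearized equation, and section 7 concludes the proof.

\section{Preliminaries}

\subsection{\bf The structure equations}

Except in section 3, $M$ is as in the Main Theorem. Until the last step of the proof we assume that $M$ is simply connected. We regard $TM$ as a complex vector bundle. After rescaling $g$, there is an $SU(3)$-bundle $\pi:P\to M$ of unitary frames $(e_1,e_2,e_3)$, with the canonical connection $\nabla$, such that
\begin{equation}\label{eqn:2.1}
d\pi=\sum\theta^ie_i,\qquad \nabla e_j=\sum\kappa_{ij}e_i,\qquad
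d\theta^i=-\sum_l\kappa_{il}\wedge\theta^l+\bar\theta^j\wedge\bar\theta^k,
\end{equation}
where $(ijk)$ is a cyclic permutation of $(123)$ in the last formula (see \cite[\S4.3]{Br2}). The forms $\omega=\frac i2\sum\theta^j\wedge\bar\theta^j$ and $\Omega=\theta^1\wedge\theta^2\wedge\theta^3$ satisfy
\begin{equation}\label{eqn:2.2}
d\omega=3\Im\Omega,\qquad d(\omega^2)=0 .
\end{equation}

Let $B_i,\bar B_i$ be the horizontal complex vector fields dual to $\theta^i,\bar\theta^i$. We identify $m\in\mathfrak{sl}(3,\C)$ with the vertical complex field on which $\kappa=m$. For $i\ne j$ let $E_{ij}$ be the field given by the elementary matrix, so that $\bar E_{ij}=-E_{ji}$. All these fields are divergence free for the natural volume of $P$.

For a vector field $X=\sum X^ie_i$ on $M$ we have $dX^i=-\sum\kappa_{ij}X^j$ along the fibres. Put $X^i_{\bar j}=\bar B_jX^i$. By \eqref{eqn:2.1} and Cartan's formula, $X$ preserves $J$ if and only if
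\begin{equation}\label{eqn:2.3}
X^i_{\bar j}=\sum_k\e_{ijk}\bar X^k .
\end{equation}
Such a field preserves the Nijenhuis tensor $N_J$. By \eqref{eqn:2.1}, the trace of $N_J(v,N_J(v,\cdot))$ is a non-zero constant multiple of $g(v,v)$. Hence $X$ also preserves $g$ and $\omega$.

The divergence of a multivector field $w$ is defined by $\int\eta(\dv w)=-\int d\eta(w)$ for all forms $\eta$. In particular,
$$
\dv(X\wedge Y)=[X,Y]+(\dv X)Y-(\dv Y)X .
$$

\subsection{\bf Three equations on $SU(3)$}

The indices $a,b$ take the values $1,2$. Put $H=\C e_1+\C e_2$ and $L=\C e_3$. Let $K=S(U(2)\times U(1))$, with Lie algebra $\fk$, and put
$$
\fa=\operatorname{span}_\C\{E_{31},E_{32},\fk\},\qquad R=i\operatorname{diag}(1,1,-2)\in\fk .
$$
Then $\sum_a[E_{3a},\bar E_{3a}]=-iR$. Let $G\cong SU(3)$ be a fibre of $P$, and identify the corresponding tangent space of $M$ with $\C^3$. We give $G/K=\C P^2$ the complex structure for which the $E_{a3}$ have type $(0,1)$. Then $H$ is a holomorphic subbundle of the trivial bundle $\C^3$, and $L\cong\C^3/H\cong\mathcal O(1)$. Thus the holomorphic sections of $L$ come from constant vectors, and those of $H^*$ from constant covectors.

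We call a function or vector field \emph{odd} if it changes sign under $\operatorname{diag}(-1,-1,1)\in K$. An odd function has mean zero on $G$.

\begin{lemm}\label{lem:2.1}
The following hold on $G$. The solutions depend linearly on the data, and smoothly on parameters.
\begin{enumerate}
\item A complex function of mean zero is the divergence of a section of $\fa$.
\item A real divergence free field is the divergence of a real section of $\fa\wedge\bar\fa$.
\item A $K$-invariant function $G\to\C^3$ with values in $H$ and mean zero equals $\sum_aE_{a3}Y_a$, where the $Y_a$ are odd functions with values in $H$.
\end{enumerate}
\end{lemm}

\begin{proof}
In each case we use an operator whose transpose has injective symbol. Its range is the annihilator of the kernel of the transpose, and a Green operator provides the solution.

(1) The symbol condition holds because $\fa+\bar\fa=\mathfrak{sl}(3,\C)$. A function killed by $\fa$ is antiholomorphic on $\C P^2$, hence constant.

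(2) Since $b_1(G)=0$, the field is the divergence of some real bivector field. A real bivector lies in $\fa\wedge\bar\fa$ exactly when $\kappa_{31}\wedge\kappa_{32}$ vanishes on it. So it suffices to show that $v\mapsto(\kappa_{31}\wedge\kappa_{32})(\dv v)$ maps real trivector fields onto complex functions. Up to sign, the transpose is $f\mapsto d\Re(f\kappa_{31}\wedge\kappa_{32})$. Its symbol is injective, because this $2$-form has rank four where $f\neq0$. If the form is closed, it descends to the real part of a holomorphic $2$-form on $\C P^2$, and so $f=0$.

(3) Restrict to pairs $(Y_a)$ for which $\sum Y_a\otimes E_{a3}$ is $K$-invariant. Such $Y_a$ are odd. On $\C P^2$ the transpose of the operator is $-\db$ on $H^*$, whose kernel consists of the constant covectors.
\end{proof}

\subsection{\bf An auxiliary bundle}

Let $T=\C/\Lambda$ be the elliptic curve $\zeta^2=1-w^4$, with flat coordinate $x$. Let $U(1)\subset K$ be the central circle generated by $R$. Choose a principal $U(1)$-bundle $Q\to T$ with a connection of constant non-zero curvature, and put
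$$
\cP=(Q\times_{U(1)}P)\times\Sp^2 .
$$
The factor $\Sp^2$ will serve to make vector fields divergence free, and $T$ to avoid branch points.

The fibres $\cP_x\cong P\times\Sp^2$ of $\cP\to T$ are simply connected and have dimension $16$. We give $\cP$ its natural probability measure, and a metric for which these fibres are mutually isometric. We compute in local trivializations of $Q$. The map $\pi:\cP\to M$, the bundles $H,L,\fa$ and the action of $K\times SO(3)$ are globally defined. Moreover, $H$ with its frame $e_1,e_2$ is the pull-back of a Hermitian bundle $H_T$ over $T$. The horizontal lift $Z_T$ of $\partial/\partial x$ is divergence free, and we choose the sign of the curvature so that
$$
[Z_T,\bar Z_T]=i\mu_0R,\qquad\mu_0>0 .
$$

From now on, \emph{vertical} means tangent to the fibres $G\times\Sp^2$ of $\cP\to T\times M$. A complex vector field is called \emph{admissible} if it is a section of
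$$
\cA=\operatorname{span}_\C\{B_1,B_2,\fa,T\Sp^2\}.
$$
Then $\cA+\bar\cA$ is the complexification of the bundle $\cD$ of real vectors that are tangent to the $\cP_x$ and satisfy $\theta^3=0$. Put $Z^\wedge=\sum\theta^i(Z)e_i$. For sections $Z,W$ of $\cA+\C Z_T$, the equations \eqref{eqn:2.1} and $\kappa_{3a}(\bar W)=0$ give
\begin{equation}\label{eqn:2.4}
[Z,\bar W]^\wedge=-\nabla_{\bar W}Z^\wedge\in H .
\end{equation}
For $Z$ tangent to the $\cP_x$, let $\pi_*Z$ be the mean of $d\pi(Z)$ over $G\times\Sp^2$. This is a vector field on $M$ depending on $x$, and its divergence is the mean of $\dv Z$.

\begin{lemm}\label{lem:2.2}
\begin{enumerate}
\item A function with mean zero on each $G\times\Sp^2$ is the divergence of a vertical admissible field.
\item For each vector field $w$ of type $(1,0)$ on $M$ there is a $K$-invariant admissible field $W$, independent of $x$, with $\pi_*W=w$ and $\dv W=\dv w$.
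\item A function with mean zero on each $\cP_x$ is the divergence of an admissible field.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), invert the Laplacian of $\Sp^2$ and apply Lemma \ref{lem:2.1}(1) to the mean over $\Sp^2$. For (2), correct $\frac32\sum_a\theta^a(w)B_a$ by (1) and average over $K$. For (3), write the mean over $G\times\Sp^2$ as $\frac12\Delta_M\phi$. By \eqref{eqn:2.2} this is the divergence of $(\operatorname{grad}\phi)^{1,0}$. Now apply (2), with $x$ as a parameter, and then (1).
\end{proof}

Let $y_1,y_2,y_3$ be the coordinate functions on $\Sp^2$. For a section $W$ of $\fa$ that does not depend on $y$, put
$$
W^{(k)}=y_kW+\tfrac12(\dv W)\operatorname{grad}y_k,\qquad k=1,2,3 .
$$
These fields are admissible, and they are divergence free because $\Delta y_k=-2y_k$. From $\sum y_k^2=1$ we get $\sum_kW_1^{(k)}\wedge\bar W_2^{(k)}=W_1\wedge\bar W_2$. Therefore
\begin{equation}\label{eqn:2.5}
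\sum_k[W_1^{(k)},\bar W_2^{(k)}]=\dv(W_1\wedge\bar W_2).
\end{equation}

\section{Proof of Theorem \ref{thm:1.2}}

We assume the Main Theorem, whose proof does not use this section. It suffices to prove the assertion for one factor in Theorem \ref{thm:1.1}. The Main Theorem covers the $6$-dimensional factors. A twistor space is the union of its fibres, which are almost complex spheres.

Consider a compact simply connected $3$-symmetric space. Let $\mathfrak g^\C=\mathfrak h^\C+\fm^++\fm^-$ be the eigenspace decomposition of the automorphism of order three, where $\mathfrak g$ is compact and acts effectively, and $\fm^+=T^{1,0}$. If $\mathfrak h$ were zero, $\mathfrak g$ would be nilpotent, hence abelian, which is impossible. So a maximal torus $\mathfrak t\subset\mathfrak h$ has a weight vector $v\in\fm^+$ of non-zero weight. The bracket $[v,\bar v]$ lies in $\mathfrak t^\C$ and is a non-zero multiple of the dual of this weight. Hence $\Re v$, $\Im v$ and $i[v,\bar v]$ span a copy of $\mathfrak{su}(2)$. Its orbit through the origin is a closed almost complex surface, and the translates of this orbit cover the space. \qed

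\section{An almost flat connection}

\subsection{\bf The leading term}

Fix a smooth real function $\tau\not\equiv0$ on $T$ with support in a disc. Over this disc we use one fixed trivialization of $Q$. Put
$$
\tilde B_1=B_1+\tau E_{32},\qquad\tilde B_2=B_2-\tau E_{31}.
$$
The role of $\tau$ will appear in Lemma \ref{lem:6.1}. By \eqref{eqn:2.4}, the imaginary divergence free field $\sum_a[\tilde B_a,\overline{\tilde B}_a]$ is tangent to the fibres $G$. By Lemma \ref{lem:2.1}(2), its negative is the divergence of the skew-symmetrization of a Hermitian section of $\fa\otimes\bar\fa$. Add to this section a large multiple $\mu_1$ of $\sum E_{3a}\otimes\bar E_{3a}+\sum V\otimes V$, with $V$ running over a basis of $\fk$. The result is positive definite, so it is a finite sum $\sum Y_m\otimes\bar Y_m$. The sections $Y_m$ span $\fa$ at each point, and
\begin{equation}\label{eqn:4.1}
\sum_a[\tilde B_a,\overline{\tilde B}_a]+\sum_m\dv(Y_m\wedge\bar Y_m)=-i\mu_1R .
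\end{equation}

For a large parameter $\lambda$, put $Z_0=\lambda Z_T$, and let $Z_1,Z_2,\dots$ be the following finite list of divergence free admissible fields:
\begin{enumerate}
\item[(I)] $Z_j=\sum_ac^a_j(x)\tilde B_a$ for $1\le j\le4$, where the $c_j$ are sections of $H_T$ with $\sum_jc_j^a\bar c_j^b=\delta_{ab}$, to be chosen below;
\item[(II)] the fields $Y_m^{(k)}$;
\item[(III)] globally defined fields $(\mu_0\lambda^2-\mu_1)^{1/2}\sum_ad_j^a(x)E_{3a}$, with $\sum_jd_j^a\bar d_j^b=\delta_{ab}$;
\item[(IV)] the fields $\lambda V$, where $V$ runs over a basis of $\fk\oplus\mathfrak{so}(3)$ that is orthonormal for an invariant inner product.
\end{enumerate}
By \eqref{eqn:2.5} and \eqref{eqn:4.1},
\begin{equation}\label{eqn:4.2}
\sum_{j\ge0}[Z_j,\bar Z_j]=i\mu_0\lambda^2R-i\mu_1R-i(\mu_0\lambda^2-\mu_1)R=0 .
\end{equation}

Let $\Sigma$ be the hyperelliptic curve $\zeta^2=1-w^{4k}$, with $k$ so large that its genus exceeds the length of the list. We give $\Sigma$ a conformal metric with area form $dA$ and area one. Let $\varphi:\Sigma\to T$ be the map $(w,\zeta)\mapsto(w^k,\zeta)$. The forms $w^jdw/\zeta$, $0\le j\le2k-2$, are an orthogonal basis of the holomorphic $1$-forms. We normalize and number them as $\alpha_0,\alpha_1,\dots$, so that
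$$
i\int_\Sigma\alpha_j\wedge\bar\alpha_l=\delta_{jl},\qquad\alpha_0=\varphi^*dx,
$$
and so that $\alpha_1,\alpha_2$ correspond to the exponents $0$ and $2k-2$. The second condition fixes the scale of $x$, which affects only the value of $\mu_0$.

The forms $\alpha_1,\alpha_2$ have no common zero. Hence, for generic sections $c_1,\dots,c_4$ of $H_T$, the section
$$
\alpha=\sum_{j=1}^4c_j(x)\,\alpha_j(z)
$$
of $\Lambda^{1,0}\Sigma\otimes H_T$ over $\Sigma\times T$ is transverse to zero, and the $c_j$ span $H_T$ everywhere. We apply the automorphism $(\sum c_jc_j^*)^{-1/2}$ of $H_T$ to obtain the normalization in (I). This preserves transversality. Finally, put
$$
A_1=\sum_{j\ge0}(Z_j\alpha_j+\bar Z_j\bar\alpha_j).
$$
This is a closed real $1$-form on $\Sigma$ with values in the vector fields on $\cP$.

\subsection{\bf The higher order terms}

\begin{lemm}\label{lem:4.1}
Let $Y$ be a divergence free section of $\cD$. Suppose that $\int_\cP\pi^*\eta(Y)=0$ for every $1$-form $\eta$ on $M$ with $(d\eta)^{1,1}=0$. Then there are divergence free admissible fields $W_j$ such that
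\begin{equation}\label{eqn:4.3}
Y=\Im\sum_j[W_j,\bar Z_j].
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{eqn:2.4}, every field of the form \eqref{eqn:4.3} is a divergence free section of $\cD$. We subtract such fields from $Y$ in five steps. The operator $\eta\mapsto((d\eta)^{1,1},d^*\eta)$ on real $1$-forms of $M$ has injective symbol. Let $\cK$ be its kernel, which has finite dimension.

\emph{Step 1.} Let $\eta\in\cK$. By \eqref{eqn:2.2} we have $d(\eta\wedge\omega^2)=0$, so $J\eta^\sharp$ is divergence free, as is $\eta^\sharp$. Let $W$ be the divergence free lift of $(\eta^\sharp)^{1,0}$ given by Lemma \ref{lem:2.2}(2). It commutes with $\bar Z_T$. For a real function $\phi$ of mean zero on $T$, solve $\partial f/\partial\bar x=-2i\phi$. Then $\pi_*\Im[fW,\bar Z_T]=\phi\,\eta^\sharp$. By hypothesis, the components of $\pi_*Y(x)$ along $\cK$ have mean zero on $T$. So we may assume that $\pi_*Y(x)$ annihilates $\cK$ for every $x$.

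In the remaining steps we take $W_0=0$. The problem is then linear over the functions on $T$, so we may work in a trivialization of $Q$. We may also use $\tilde B_a$, $E_{3a}$ and $V$ in place of the fields (I), (III) and (IV).

\emph{Step 2.} By elliptic theory, $\pi_*Y(x)=\dv w+\operatorname{grad}\phi$ for a real bivector field $w$ of type $(1,1)$. The gradient vanishes, since $\pi_*Y(x)$ is divergence free. The map which sends a Hermitian matrix $h$ to the mean over $G$ of $\operatorname{pr}_Hh\operatorname{pr}_H$ is self-adjoint and positive definite, hence invertible. So $w$ is the mean of $d\pi\big(\Im\sum h^{ab}B_a\wedge\bar B_b\big)$ for some Hermitian tensor $h$ on $M$. The fields $\sum_ah^{ab}B_a$ are odd. By Lemma \ref{lem:2.2}(1), adding vertical admissible fields turns them into divergence free fields $W_b$. Then $\pi_*\Im\sum[W_b,\overline{\tilde B}_b]=\dv w$. So we may assume that $\pi_*Y=0$.

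\emph{Step 3.} Let $Y^0$ be the average of $Y$ under $K\times SO(3)$. Inverting the Casimir operator, we write $Y-Y^0=\sum_V[Y_V,V]$, where the $Y_V$ are divergence free sections of $\cD$ with average zero. An equivariant bundle map gives real fields $Y'_V$, with average zero, such that $W_V=Y_V'+iY_V$ is admissible. The function $\dv Y_V'$ has mean zero on each orbit. We can therefore remove it by adding to $Y'_V$ a real field tangent to the orbits, and $W_V$ remains admissible. Since $\Im[W_V,V]=[Y_V,V]$, we may replace $Y$ by $Y^0$.

\emph{Step 4.} By Lemma \ref{lem:2.1}(3), there are odd horizontal admissible fields $W_a$ with $\sum E_{a3}W_a^\wedge=2iY^\wedge$. We make them divergence free by Lemma \ref{lem:2.2}(1). By \eqref{eqn:2.4}, the field $\Im\sum[W_a,\bar E_{3a}]$ has the same horizontal part as $Y$. So we may assume that $Y$ is vertical.

\emph{Step 5.} Repeat Step 3 with the group $SO(3)$ alone. Then $Y$ is independent of $y$ and tangent to the fibres $G$. As the $Y_m$ span $\fa$, Lemma \ref{lem:2.1}(2) gives $Y=\dv\Im\sum W_m\wedge\bar Y_m$ with sections $W_m$ of $\fa$. By \eqref{eqn:2.5} and (II), this field has the form \eqref{eqn:4.3}.
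\end{proof}

Let $A$ be a real $1$-form on $\Sigma$ with values in the vector fields on $\cP$, and let $\rho$ be a function on $\Sigma\times\cP$. With $d$ acting on $\Sigma$ and $\dv$ on $\cP$, put
$$
\cF=dA+\tfrac12[A,A],\qquad\cG=d\rho+\dv(\rho A).
$$
In real coordinates on $\Sigma$, the horizontal lifts $X_i=\partial_i+A(\partial_i)$ satisfy $[X_1,X_2]=\cF(\partial_1,\partial_2)$ and $\dv(\rho X_i)=\cG(\partial_i)$. Thus $\cF$ is the curvature of the connection $A$, and $\cG$ measures its failure to preserve the density $\rho$. It follows that
\begin{gather}
d\cG+\dv(A\wedge\cG)=\dv(\rho\cF),\label{eqn:4.4}\\
\int_\Sigma\int_\cP\big(\rho\,\eta(\cF)+\cG\wedge\eta(A)\big)=0\label{eqn:4.5}
\end{gather}
for every $1$-form $\eta$ on $\cP$ with $d\eta(X_1,X_2)=0$. The first identity is the commutator of the Lie derivatives of a density along $X_1$ and $X_2$. For the second, multiply $d\eta(X_1,X_2)=X_1\eta(X_2)-X_2\eta(X_1)-\eta([X_1,X_2])$ by $\rho$ and integrate.

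An estimate $O(\cdot)$ for a smooth object is meant in every $C^k$ norm, unless stated otherwise.

\begin{prop}\label{prop:4.1}
For every $N\ge3$ there are polynomials in $r$,
$$
A=\sum_{k=1}^{N-1}r^kA_k,\qquad\rho=1+\sum_{k=2}^{N-1}r^k\rho_k,
$$
with $\cF=O(r^N)$ and $\cG=O(r^N)$. For $k\ge2$, the form $A_k^{1,0}$ has admissible values and $\rho_k$ has mean zero on each $\cP_x$. The hyperelliptic involution multiplies $A_k$ and $\rho_k$ by $(-1)^k$.
\end{prop}

\begin{proof}
Suppose that the terms of order less than $k$ have been chosen so that $\cF,\cG=O(r^k)$. This holds for $k=2$. The coefficients $\cF_k,\cG_k$ of $r^k$ have parity $(-1)^k$. By \eqref{eqn:2.4}, $\cF_k$ takes values in $\cD$.

We first arrange that $Y=\int_\Sigma\cF_k$ vanishes. For odd $k$ this holds by parity, and for $k=2$ by \eqref{eqn:4.2}. Let $k\ge4$ be even. Taking $\eta$ exact in \eqref{eqn:4.5} shows that $\dv Y=0$. We may also take $\eta$ to be the pull-back of a form with $(d\eta)^{1,1}=0$, because $d\pi(A^{1,0})$ has type $(1,0)$. So $Y$ satisfies the hypotheses of Lemma \ref{lem:4.1}. Add to $A_{k-1}$ the form
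\begin{equation}\label{eqn:4.6}
\sum_j(W_j\alpha_j+\bar W_j\bar\alpha_j),
\end{equation}
with $W_j$ admissible and divergence free. This preserves $\cF,\cG=O(r^k)$ and changes $Y$ by $2\Im\sum[W_j,\bar Z_j]$. Thus we can achieve $Y=0$.

Using a splitting $\cD\to\cA$, write $\cF_k=\Phi+\bar\Phi$, where the $2$-form $\Phi$ has values in $\cA$ and integral zero. Solve $dA_k^{1,0}=-\Phi$ on $\Sigma$ by a $(1,0)$-form of parity $(-1)^k$. Then $\cF=O(r^{k+1})$.

By \eqref{eqn:4.4}, the new $\cG_k$ is closed. It has mean zero on each $\cP_x$, since $\rho$ has mean one there and the $T$-component of $A$ is a translation. If $k$ is even, $\cG_k$ is exact, because the involution acts by $-1$ on $H^1(\Sigma)$. If $k$ is odd, we cancel the harmonic part of $\cG_k$ by adding to $A_k$ a form \eqref{eqn:4.6}. This time we sum over all the $\alpha_j$ and prescribe $\dv W_j$ by Lemma \ref{lem:2.2}(3). This does not change $\cF_k$. Finally we solve $d\rho_k=-\cG_k$, with the required parity and mean.
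\end{proof}

The leading term of $\theta(A)=(\theta^1(A),\theta^2(A))$ is $r\alpha$, which has zeros. The next lemma will keep our surfaces away from them. From now on,
$$
r=\frac1{\lambda n},\qquad n\text{ a large integer}.
$$

\begin{lemm}\label{lem:4.2}
There is a $\lambda_0$, independent of $N$, with the following property. For $\lambda\ge\lambda_0$ and all large $n$, there is a point $x_*\in T$, depending on $n$, such that $|\theta(A)|\ge2r^2$ at all points of $\Sigma\times\cP$ where $nx=\varphi(z)+x_*$.
\end{lemm}

\begin{proof}
No non-zero holomorphic $1$-form is invariant under the involution. Hence $\theta^a(A_2)$ is the unique invariant $(1,0)$-form with
$$
d\theta^a(A_2)=-\sum_{j,l}\theta^a([Z_j,\bar Z_l])\,\alpha_j\wedge\bar\alpha_l .
$$
By \eqref{eqn:2.4}, only the $Z_j$ in (I) contribute. The coefficient vanishes if $Z_l$ is in (I) or (III). It is independent of $\lambda$ if $Z_l$ is in (II). It is $\lambda$ times a function of $x$ if $l=0$ or $Z_l$ is in (IV). So $\theta(A_2)=\lambda\alpha'+\alpha''$, where $\alpha',\alpha''$ do not depend on $\lambda$ or $N$, and $\alpha'$ depends only on $(z,x)$. Therefore
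$$
\theta(A)=r(\alpha+\alpha'/n)+r^2\alpha''+O(r^3).
$$

By transversality, $\alpha+\alpha'/n$ has a bounded number of zeros in $\Sigma\times T$, and its norm is at least a fixed multiple of the distance to them. Choose $x_*$ at a definite distance from their images under the map $(z,x)\mapsto nx-\varphi(z)$. This map has Lipschitz constant $O(n)$. So $|\alpha+\alpha'/n|\ge c/n=c\lambda r$ on the preimage of $x_*$, with $c>0$ independent of $\lambda$ and $N$. It suffices to take $c\lambda_0\ge\sup|\alpha''|+3$.
\end{proof}

\section{Closed approximate solutions}

Fix $\lambda\ge\lambda_0$ and $N\ge100$, and put
$$
\delta=r^N,\qquad\ell=r^{N/20}.
$$
Constants may depend on $\lambda$ and $N$, but not on $r$. A finite covering of $\Sigma$ carries the lifted metric. Its $L^p$ norms are taken for the normalized area measure, and $\|\cdot\|$ is the $L^2$ norm. We write $z$ for the projection to $\Sigma$. Let $D=d+\kappa_{33}$ be the connection on $L$.

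\begin{prop}\label{prop:5.1}
For a sequence $n\to\infty$ there are connected unbranched coverings $\Sigma_r\to\Sigma$, of degree $d_r=O(r^{-16N-2})$, and smooth maps $U:\Sigma_r\to\cP$ with the following properties.
\begin{enumerate}
\item $dU=A(z,U)+O(\ell)$ and $|\theta(dU)|\ge r^2$.
\item For every continuous function $\phi$ on $\Sigma\times\cP$, the mean of $\phi(z,U)$ over $\Sigma_r$ tends to the mean of $\phi$.
\item Let $f_r$ be sections of $U^*L$ such that $\|f_r\|+r^{-1}\|Df_r\|$ is bounded as $r\to0$. Then a subsequence converges to some $f\in L^2(\cP,L)$, in the sense that $\|f_r-f'\circ U\|\to\|f-f'\|$ for all continuous $f'$. The same holds for functions.
\end{enumerate}
\end{prop}

We need a combinatorial lemma. Partition each $\cP_x$ into the same number, comparable with $\delta^{-16}$, of cells of diameter $O(\delta)$. We require the cells to have equal measure for the density $\rho(z_0,\cdot)$, where $z_0\in\Sigma$ is a base point. A closed connected Riemannian $d$-manifold has, for all large $k$, a partition into $k$ sets of equal volume and diameter $O(k^{-1/d})$ \cite{G-L}. Moser's lemma \cite{Mo} transfers such a partition to our density $1+O(r^2)$. Let $S'_x$ consist of one point from each cell, and let $S_x=S'_x\times\{0,1\}$. We regard the elements of $S_x$ as points of $\cP_x$.

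\begin{lemm}\label{lem:5.1}
Let $\psi$ be a permutation of $S'_x$ which moves points by $O(\delta)$. Then, for small $r$, $\psi\times\mathrm{id}$ is a product of three commutators of permutations of $S_x$ which move points by $O(\ell)$.
\end{lemm}

\begin{proof}
Choose a maximal $\ell$-separated set of \emph{vertices} in $\cP_x$. Pairs and triples of vertices of diameter at most $10\ell$ are called edges and triangles. Assign to each $s\in S'_x$ a nearest vertex $v(s)$, and call the fibres of $v$ \emph{boxes}. Each box contains at least $c\ell^{16}|S_x'|$ points.

Call $s$ \emph{crossing} if $v(\psi s)\ne v(s)$. A crossing point lies within $O(\delta)$ of the bisector of two nearby vertices. So there are $O(\delta/\ell)|S'_x|$ crossing points. The sum of their oriented edges $[v(s),v(\psi s)]$ is an integral $1$-cycle.

Join each vertex to a base vertex by a path of $O(1/\ell)$ edges. This writes the cycle as a sum of $O(\delta/\ell)|S_x'|$ loops of bounded length. Since $\cP_x$ is compact and simply connected, these loops bound discs with uniformly bounded Lipschitz constants. Subdividing such a disc gives a chain of $O(\ell^{-2})$ triangles. Thus the cycle bounds a sum of $O(\delta\ell^{-3})|S'_x|=O(\ell^{17})|S'_x|$ oriented triangles.

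For each of these triangles choose one point in each of its three boxes. There is room to choose all these points distinct, and different from the images of crossing points. Let $\psi_1$ be the product of the resulting disjoint $3$-cycles. The $1$-cycle associated with $\psi'=\psi_1^{-1}\psi$ is zero. That is, $\psi'$ moves equally many points in the two directions between any two boxes. Pair these points, and let $\psi_3$ be the involution that exchanges the points of each pair. Then $\psi_2=\psi'\psi_3$ preserves every box. Hence $\psi=\psi_1\psi_2\psi_3$, and the orbits of each $\psi_i$ have diameter $O(\ell)$.

Finally, write $\psi_i\times\mathrm{id}=\chi_0\chi_1$, where $\chi_j$ acts only on $S'_x\times\{j\}$. Then $\chi_1=\chi\chi_0^{-1}\chi^{-1}$ for a permutation $\chi$ which preserves each doubled orbit of $\psi_i$. So $\psi_i\times\mathrm{id}=[\chi_0,\chi]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:5.1}]
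\emph{Step 1: handles with almost trivial holonomy.} Let $\Gamma=\pi_1(\Sigma,z_0)$, with loops composed from right to left. Parallel transport for $A$ along a fixed loop $\gamma$ is a diffeomorphism
$$
\Phi_\gamma=\exp(rX_\gamma)+O(r^2),\qquad X_\gamma=\int_\gamma A_1,
$$
of $\cP$. It covers the translation of $T$ by $\frac1n\int_\gamma\alpha_0$. By Proposition \ref{prop:4.1}, it preserves the density $\rho(z_0,\cdot)$ up to $O(\delta)$, and a homotopy of $\gamma$ changes it by $O(\delta)$. In particular, $\Phi_\gamma=\mathrm{id}+O(\delta)$ if $\gamma$ lies in the $N$-th term $\Gamma_N$ of the lower central series.

The group $\Gamma/\Gamma_N$ is finitely generated, nilpotent and not virtually cyclic. So it has one end and is residually finite. The corresponding covering of $\Sigma$ has one end and is not simply connected, hence it is not planar. Translating a handle, we find in it a compact subsurface with one boundary circle and any prescribed genus $k_0$. By residual finiteness, this subsurface embeds in a finite intermediate covering $\Sigma'$ of $\Sigma$. Thus $\pi_1(\Sigma')$ has standard generators $a_i,b_i$, with $\prod[a_i,b_i]=1$, such that $a_i,b_i\in\Gamma_N$ for $i\le k_0$. We call the other generators \emph{ordinary}. The number $k_0$ is chosen in Step 2, independently of $r$.

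\emph{Step 2: a finite action.} Let $\Lambda'\subset\Lambda$ be the period lattice of $\alpha_0$ on $\Sigma'$, and let $n$ be a multiple of its index. Choose $x_n$ with $nx_n=\varphi(z_0)+x_*$, and put
$$
T_n=x_n+(\tfrac1n\Lambda')/\Lambda,\qquad S=\bigcup_{x\in T_n}S_x .
$$
Let $\gamma$ be an ordinary generator. By Moser's lemma, $\Phi_\gamma:\cP_x\to\cP_{x'}$ is within $O(\delta)$ of a measure preserving map. By Hall's marriage theorem, as in \cite{La}, there is a bijection $S'_x\to S'_{x'}$ within $O(\delta)$ of $\Phi_\gamma$. We let $\gamma$ act on $S$ by these bijections, and trivially on the factor $\{0,1\}$.

The element $\prod_{i>k_0}[a_i,b_i]$ lies in $\Gamma_N$. So it preserves each $S_x$ and moves points by $O(\delta)$. By Lemma \ref{lem:5.1}, we can let $a_i,b_i$ for $i\le3$ act so that $\prod_{i\le3}[a_i,b_i]$ is its inverse. For $3<i\le k_0$ we let $b_i$ act trivially. The relation then holds however the remaining $a_i$ act.

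We use these $a_i$ to mix nearby points. By the existence of expanders (see \cite{H-L-W}), there are absolute constants $k_1,C$ such that every finite set has permutations $\chi_1,\dots,\chi_{k_1}$ with $\operatorname{Var}f\le C\sum\|f\circ\chi_i-f\|^2$ for all $f$. Consider the balls of radius $3\ell$ in $\cP_x$ about the vertices. They can be divided into $k_2$ families of disjoint balls, with $k_2$ independent of $r$. Each family gives $k_1$ permutations of $S_x$, which act as such $\chi_i$ on each of its balls. We take $k_0=3+k_1k_2$ and let the remaining $a_i$ act by these permutations.

We now have an action of $\pi_1(\Sigma')$ on $S$, in which each fixed $\gamma$ acts within $O(\ell)$ of $\Phi_\gamma$. Let $\Sigma_r\to\Sigma'$ be the covering with this monodromy. Its degree is $|S|=O(n^2\delta^{-16})$.

\emph{Step 3: the map $U$.} In the universal cover of $\Sigma$, fix a disc $\mathbb D$, centred over $z_0$, which contains a fundamental domain of $\Sigma'$ in its interior. Each $s\in S$ gives a local parametrization $\mathbb D\to\Sigma_r$, and these cover $\Sigma_r$ with bounded multiplicity. Define $U_s:\mathbb D\to\cP$ by parallel transport of the point $s$ along the radii. As $\cF=O(\delta)$, we have $dU_s=A(z,U_s)+O(\delta)$. Moreover, $U_s$ satisfies $nx=\varphi(z)+x_*$ exactly.

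The transitions between these parametrizations are given by a fixed finite set of elements of $\pi_1(\Sigma')$. By Step 2, the maps $U_s$ therefore agree on overlaps up to $O(\ell)$. We patch them with a partition of unity, using an embedding of $\cP$ in a Euclidean space and the nearest point projection. The resulting map $U$ satisfies (1), by Lemma \ref{lem:4.2}. On the disc of $s$ it stays within $O(r)$ of $s$. Since $S$ becomes equidistributed in $\cP$, this proves (2).

\emph{Step 4: short words reach all nearby points.} We claim that there is a $c>0$ with the following property. For each $\e\in(0,1)$ there are $C_\e,t_\e>0$ such that, for small $r$ and $\ell\le t\le t_\e$, there is a finite family of words in the ordinary generators satisfying:
\begin{enumerate}
\item[(a)] each word preserves every $S_x$ and has length at most $C_\e(\sqrt t+\sqrt r)/r$;
\item[(b)] if $s,s'\in S_x$ and $d(s,s')\le t$, then $d(ws,s')\le\e t$ for a proportion at least $c\e^{16}$ of the words $w$.
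\end{enumerate}

The other generators are null-homologous in $\Sigma$. So the $X_\gamma$ of the ordinary generators span the same space as the fields $\Re Z_j,\Im Z_j$. For each $j\ge2$, their iterated brackets $Y_1,\dots,Y_m$ of length exactly $j$ are tangent to the $\cP_x$ and span $T\cP_x$ at every point. Indeed, on $\cP_x$ the fields (I), (III) and (IV) span $\mathfrak{su}(3)\oplus\mathfrak{so}(3)$ and the fields $\Re B_a,\Im B_a$. This Lie algebra is perfect, and its brackets with the latter fields span all six horizontal directions.

Put $t'=\e t/C_1$, with $C_1$ a large constant. Let $j\ge2$ be minimal with $r^j\le t'$; then $j\le N$. Put $k=\lfloor(t'/r^j)^{1/2}\rfloor$ and $h=k^2r^j$. Then
$$
t'/4\le h\le t',\qquad kr\le\sqrt t+\sqrt r .
$$
Write $Y_i=[X_\gamma,X']$. An iterated commutator $\gamma'$ of $j-1$ ordinary generators has $\Phi_{\gamma'}=\exp(\pm r^{j-1}X')+O(r^j)$. Hence the holonomy of $w_i=[\gamma^k,\gamma'^k]^{\pm1}$ is $\exp(hY_i)+O(hkr)$. Our family consists of the words
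$$
w=w_1^{n_1}\cdots w_m^{n_m},\qquad|n_i|\le C_2/\e ,
$$
where $C_2$ is large compared with $C_1$. They satisfy (a).

For small $t_\e$ and $r$, these words have length at most $1/r$. Their action on $S$ is then within $O(\delta/r)$ of their holonomy. So, in normal coordinates at $s$, the word $w$ moves $s$ by $h\sum n_iY_i$, with an error less than $\e t/4$. The linear map $(n_i)\mapsto\sum n_iY_i(s)$ is onto a $16$-dimensional space, uniformly in $s$. Thus the real points of the cube $|n_i|\le C_2/\e$ for which $h\sum n_iY_i$ is within $\e t/4$ of $s'$ have relative measure at least $c\e^{16}$. Rounding to integers changes $h\sum n_iY_i$ by less than $\e t/4$ if $C_1$ is large. This proves (b).

\emph{Step 5: compactness.} For a function $f$ on $S$, use the normalized counting measure and put
$$
E=\frac1r\max_\gamma\|f\circ\gamma-f\|,\qquad
\fm(t)^2=\frac{t^{-16}}{|T_n|}\sum_{x\in T_n}\frac1{|S_x|^2}\sum_{\substack{s,s'\in S_x\\ d(s,s')\le t}}|f(s)-f(s')|^2,
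$$
where $\gamma$ runs over all the generators. Two points at distance at most $\ell$ lie in a common ball of Step 2. So the expander inequality gives $\fm(t)\le C_\e rE$ for $\e\ell\le t\le\ell$.

For $\ell\le t\le t_\e$, average the inequality
$$
|f(s)-f(s')|^2\le2|f(s)-f(ws)|^2+2|f(ws)-f(s')|^2
$$
over the words in (b), and sum over $s,s'$. A ball of radius $\e t$ contains $O((\e t)^{16})|S_x|$ points, and each $w$ is a bijection. Together with (a), this gives
$$
\fm(t)\le C_0\,\fm(\e t)+C_\e(\sqrt t+\sqrt r)E,
$$
where $C_0\ge2$ is independent of $\e$. We iterate until the scale falls below $\ell$. This takes $k\le1+\log\ell/\log\e$ steps. Fix $\e$ so small that $C_0\sqrt\e\le\frac12$ and $C_0^{k-1}\le r^{-1/4}$. We obtain
\begin{equation}\label{eqn:5.1}
\fm(t)\le C(\sqrt t+r^{1/4})E,\qquad\ell\le t\le t_\e .
\end{equation}
In particular, an invariant function is constant on each $S_x$. As the action on $T_n$ is transitive, $\Sigma_r$ is connected.

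Now fix a small $t$. A translation of $T_n$ of length at most $t$ is induced by a word of length $O(t/r)$ in the ordinary generators, and this word moves points by $O(t)$. Hence, by \eqref{eqn:5.1}, the mean square of $f(s)-f(s')$ over all pairs in $S$ at distance at most $t$ is at most $C(\sqrt t+r^{1/4})^2E^2$. Let $f^t$ be the function on $\cP$ obtained by averaging $f$ against a Lipschitz kernel of radius $t$. Then $\|f-f^t\|\le C(\sqrt t+r^{1/4})E$ on $S$. The Lipschitz norm of $f^t$ is at most $C_t\|f\|$. The Arzel\`a--Ascoli theorem and a diagonal argument prove the analogue of (3) for functions on $S$ with $\|f\|+E$ bounded.

Given a function $f_r$ on $\Sigma_r$, let $f(s)$ be its mean on the disc of $s$. The Poincar\'e inequality on a fixed larger disc bounds both $rE$ and the $L^2$ distance of $f_r$ from these means by $C\|df_r\|$. This proves (3) for functions. For sections, embed $L$ in a trivial bundle over $\cP$, and note that $|df_r|\le|Df_r|+Cr|f_r|$.
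\end{proof}

\section{The linearized equation}

We write sections of $L$ as $fe_3$. Put $\Theta=\theta^1\wedge\kappa_{23}-\theta^2\wedge\kappa_{13}$. The $2$-form $ff'\Theta$ is unchanged when the frame is rotated by a $K$-valued function. On sections of $U^*L$ over $\Sigma_r$, define a real linear operator $\cL_r$ by
\begin{equation}\label{eqn:6.1}
i\,\overline{\cL_rf}\,dA=-D\,\overline{\db f}+f\,U^*\Theta-2i\bar f\,U^*\omega ,
\end{equation}
where $\db=D^{0,1}$. In section 7 the linearized equation will be reduced to $\cL_r$. For the real $L^2$ product we have
\begin{equation}\label{eqn:6.2}
\langle\cL_rf,f'\rangle=\frac1{d_r}\Im\int_{\Sigma_r}\big(\db f'\wedge\overline{\db f}+ff'\,U^*\Theta-2i\bar ff'\,U^*\omega\big).
\end{equation}
Since $dU=O(r)$, the Weitzenb\"ock formula gives
\begin{equation}\label{eqn:6.3}
\cL_r=\tfrac12D^*D+\text{a term of order zero and size }O(r^2).
\end{equation}

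Let $\mathcal W$ be the space of $f\in L^2(\cP,L)$ with $D_{\bar Z_j}f\in L^2$ for all $j\ge0$. It does not depend on $\lambda$, and smooth sections are dense in it by Friedrichs' lemma. The limit of $r^{-2}\cL_r$ will be the symmetric form
$$
q_\lambda(f,f')=\Re\int_\cP\Big(\sum_jD_{\bar Z_j}f'\,\overline{D_{\bar Z_j}f}+2\tau ff'-2\bar ff'\Big),\qquad f,f'\in\mathcal W .
$$

\begin{lemm}\label{lem:6.1}
For all large $\lambda$ outside a countable set, every element of the kernel of $q_\lambda$ has the form $X^3$, where $X$ is a smooth vector field on $M$ preserving $J$ and $\omega$.
\end{lemm}

\begin{proof}
We have $q_\lambda=q'+\lambda^2q''$, with $q'$ independent of $\lambda$ and
$$
q''(f,f)=\|D_{\bar Z_T}f\|^2+\mu_0\sum_a\|E_{a3}f\|^2+\sum_V\|D_Vf\|^2 .
$$
The kernels for two different values of $\lambda$ are $q''$-orthogonal. Since $L^2$ is separable, $q''$ vanishes on the kernel of $q_\lambda$ for all but countably many $\lambda$. Fix such a $\lambda$, and let $f$ be in the kernel.

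Since $q''(f,f)=0$, the section $f$ descends to $T\times P/K$. Over almost every point of $M$ it is holomorphic on $T\times\C P^2$. Therefore $f=X^3$ for an $L^2$ vector field $X$ on $M$. It follows that $D_{\bar Z_j}f=0$ unless $Z_j$ is in (I), and that $X^3_{\bar1},X^3_{\bar2}\in L^2$. These components, taken in all frames, determine the tensor $X^i_{\bar j}$, which is thus in $L^2$. Write
$$
X^i_{\bar j}=s^{ij}+\sum_k\e_{ijk}\bar X'^k ,
$$
with $s$ symmetric and $X'$ a vector field.

Take $f'=\tau\bar Y^3$, where $Y$ is any smooth vector field on $M$. We have $\overline{\tilde B}_1=\bar B_1-\tau E_{23}$, $\overline{\tilde B}_2=\bar B_2+\tau E_{13}$ and $E_{a3}\bar Y^3=\bar Y^a$. The terms of $q_\lambda(f,f')$ that are linear in $\tau$ have average zero under the centre of $SU(3)$. Hence
$$
0=\Re\int_\cP\tau^2\big(-Y^2X^3_{\bar1}+Y^1X^3_{\bar2}+2Y^3\bar X^3\big)
=\frac23\int_\cP\tau^2g(Y,X-X').
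$$
Here $s$ drops out by Schur's lemma. So $X'=X$. Next take $f'=f$. The same averaging gives
$$
0=\int_\cP\big(|X^3_{\bar1}|^2+|X^3_{\bar2}|^2-2|X^3|^2\big)=\int_\cP\big(|s^{31}|^2+|s^{32}|^2\big).
$$
So $s=0$, and $X$ satisfies the elliptic system \eqref{eqn:2.3}.
\end{proof}

We now fix $\lambda\ge\lambda_0$ as in Lemma \ref{lem:6.1}. This choice does not involve $N$. Let $\cN$ be the space of vector fields $X$ with $X^3\in\ker q_\lambda$. It consists of Killing fields, so it has finite dimension. We also write $X^3$ for $X^3\circ U$. By Proposition \ref{prop:5.1}(2), $\|X^3\|$ is uniformly equivalent to a fixed norm $|X|$ on $\cN$ when $r$ is small.

\begin{prop}\label{prop:6.1}
For small $r$ there is a linear map $h\mapsto(f,X)$, with $X\in\cN$, such that
\begin{equation}\label{eqn:6.4}
\cL_rf=h+X^3,\qquad\|f\|_{C^{2,1/2}}+|X|\le Cr^{-3}\|h\|_{C^{0,1/2}} .
\end{equation}
\end{prop}

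\begin{proof}
We first identify the limit. Let $f_r\to f$ be as in Proposition \ref{prop:5.1}(3), and let $f'$ be a smooth section over $\cP$. Integrate $Df_r\wedge\overline{f'\circ U}\,\alpha_j$ by parts, divide by $rd_r$, and let $r\to0$. This gives $|\int_\cP f\,\overline{D_{Z_j}f'}|\le C\|f'\|$, so that $f\in\mathcal W$.

By Proposition \ref{prop:5.1}(1),
$$
D\db(f'\circ U)=r^2\Big(\sum_{j,l}D_{Z_l}D_{\bar Z_j}f'\,\alpha_l\wedge\bar\alpha_j+d\big(D_{A_2^{0,1}}f'\big)\Big)(z,U)+O(r^3).
$$
Here $d$ acts on $\Sigma$ only, so the second term has integral zero over $\Sigma$. Furthermore, $\theta^a(A_1)=\alpha^a$ with $\alpha^a=\sum_{j=1}^4 c^a_j\alpha_j$. Modulo forms $\bar\alpha_j$ with $j\ge5$, we have $\kappa_{23}(A_1)=-\tau\bar\alpha^1$ and $\kappa_{13}(A_1)=\tau\bar\alpha^2$. So the coefficients of $r^2$ in $U^*\omega$ and $U^*\Theta$ have integrals $1$ and $2i\tau$ over $\Sigma$. Integrating by parts in \eqref{eqn:6.2} and using Proposition \ref{prop:5.1}(2), we find
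\begin{equation}\label{eqn:6.5}
r^{-2}\langle\cL_rf_r,f'\circ U\rangle\longrightarrow q_\lambda(f,f').
\end{equation}

Suppose that $\cL_rf=h+X^3$ and that $f$ is orthogonal to $\{Y^3:Y\in\cN\}$. We claim that, for small $r$,
\begin{equation}\label{eqn:6.6}
\|f\|+r^{-2}|X|\le Cr^{-2}\|h\| .
\end{equation}
Otherwise there is a sequence with $r\to0$, $\|f_r\|+r^{-2}|X_r|=1$ and $r^{-2}\|h_r\|\to0$. By \eqref{eqn:6.3}, $\|Df_r\|=O(r)$. So we may assume that $f_r\to f$ and $r^{-2}X_r\to X$. By \eqref{eqn:6.5}, $q_\lambda(f,f')=\langle X^3,f'\rangle$ for all $f'$. Taking $f'=X^3$ gives $X=0$. Then $f$ lies in the kernel of $q_\lambda$ and is orthogonal to it, so $f=0$. This contradicts the normalization and proves \eqref{eqn:6.6}. The map $(f,X)\mapsto\cL_rf-X^3$ on such pairs has index zero, so it is bijective.

It remains to pass to uniform norms. Proposition \ref{prop:5.1}(3) implies, by contradiction, that for each $\e>0$ and all small $r$,
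\begin{equation}\label{eqn:6.7}
\|\phi\|^2\le\e r^{-2}\|d\phi\|^2+C_\e\|\phi\|_{L^1}^2
\end{equation}
for all functions $\phi$ on $\Sigma_r$. Let $p\ge4$ and pair the equation with $|f|^{p-2}f$. By \eqref{eqn:6.3}, \eqref{eqn:6.6} and Kato's inequality, $\phi=|f|^{p/2}$ satisfies
$$
r^{-2}\|d\phi\|^2\le C_p\big(\|f\|_{L^p}^p+(r^{-2}\sup|h|)^p\big).
$$
With \eqref{eqn:6.7} this yields $\|f\|_{L^p}\le C_p(\|f\|_{L^{p/2}}+r^{-2}\sup|h|)$. Starting from \eqref{eqn:6.6}, we get $\|f\|_{L^p}\le C_pr^{-2}\sup|h|$ for every fixed power $p$ of $2$.

Take $p\ge16N+2$, so that $d_r^{1/p}=O(r^{-1})$. The unnormalized $L^p$ norm of $f$ is then at most $Cr^{-3}\sup|h|$. The surfaces $\Sigma_r$ and the operators $\cL_r$ have uniformly bounded local geometry and coefficients. So interior elliptic estimates give \eqref{eqn:6.4}.
\end{proof}

\section{Proof of the Main Theorem}

In this section $\nu$ denotes an exponent which may grow from line to line, but which does not depend on $N$. Constant factors, which may depend on $N$, are absorbed into $r^{-\nu}$ for small $r$.

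Put $u=\pi\circ U$ and pull all forms back to $\Sigma_r$. By Proposition \ref{prop:5.1}(1), the form $\theta^3$ and the $(0,1)$-parts of $\theta^a$ and $\kappa_{3a}$ are $O(\ell)$. The $(1,0)$-part of $\sum\theta^ae_a$ has norm at least $r^2/2$, so it spans a complex line in $H$. On discs of fixed size, rotate $e_1,e_2$ by $SU(2)$ so that $e_1$ spans this line. The $k$-th derivatives of the rotation are $O(r^{-2k})$. Let $\vartheta$ be the $(1,0)$-part of the new $\theta^1$. Then $|\vartheta|\ge r^2/2$, and the forms
\begin{equation}\label{eqn:7.1}
\theta^1-\vartheta,\qquad\theta^2,\qquad\theta^3,\qquad\kappa_{32}\wedge\vartheta,\qquad d\vartheta+\kappa_{11}\wedge\vartheta
\end{equation}
have $C^2$ norm at most $\ell r^{-\nu}$. For the last one we use \eqref{eqn:2.1}.

For a section $\xi=ve_2+fe_3$ of class $C^{2,1/2}$, let $u_\xi=\exp_u\xi$, where $\exp$ is the exponential map of $\nabla$. We transport the frame in parallel along the geodesics. Let $\theta^i_\xi$ be the components of $du_\xi$ in this frame, and put
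$$
\mathcal E(\xi)=(\theta^3_\xi\wedge\theta^1_\xi,\ \theta^1_\xi\wedge\theta^2_\xi).
$$
This is a globally defined $2$-form of class $C^{1,1/2}$, with values in the dual of $\C e_2\oplus\C e_3$. If $\mathcal E(\xi)=0$ and $\theta^1_\xi$ is a real isomorphism onto $\C$, then $\theta^2_\xi$ and $\theta^3_\xi$ are complex multiples of $\theta^1_\xi$. In that case $u_\xi$ is an almost complex immersion.

By \eqref{eqn:2.1} and Cartan's formula, the first variations of $\theta^2_\xi$ and $\theta^3_\xi$ at $\xi=0$ are
$$
dv+\kappa_{22}v+\kappa_{23}f+\bar f\bar\theta^1
\qquad\text{and}\qquad
Df+\kappa_{32}v-\bar v\bar\theta^1 .
$$
Put $\sigma=v\vartheta$, a $(1,0)$-form with values in $\bar L$. We use $\kappa_{11}+\kappa_{22}=-\kappa_{33}$. Up to terms which contain one of the forms \eqref{eqn:7.1} as a factor, the linearization of $\mathcal E$ is then
\begin{equation}\label{eqn:7.2}
\mathcal M\xi=\big((\db f-\bar\sigma)\wedge\vartheta,\ -D\sigma+f\Theta-2i\bar f\omega\big).
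\end{equation}
The term $\bar\sigma$ comes from the Nijenhuis tensor, and it allows us to eliminate $\sigma$.

Indeed, given $(h_1,h_2)\in C^{1,1/2}$, write $h_1=\beta\wedge\vartheta$ with $\beta$ of type $(0,1)$, and put $\sigma=\overline{\db f}-\bar\beta$. By \eqref{eqn:6.1}, the equation
\begin{equation}\label{eqn:7.3}
\mathcal M\xi-(0,\,i\bar X^3dA)=(h_1,h_2),\qquad X\in\cN,
\end{equation}
becomes $\cL_rf=h+X^3$, where $i\bar h\,dA=h_2-D\bar\beta$. We solve it by Proposition \ref{prop:6.1}. This bounds $\sigma$ in $C^{1,1/2}$. The second component of \eqref{eqn:7.3} bounds $D\sigma=\db\sigma$ in $C^{1,1/2}$, and hence $\sigma$ in $C^{2,1/2}$. Dividing by $\vartheta$, we obtain a linear solution operator for \eqref{eqn:7.3}, from $C^{1,1/2}$ to $C^{2,1/2}\times\cN$, of norm at most $r^{-\nu}$.

Locally, $\theta^i_\xi$ is a fixed smooth function of the frame and of $(v,f)$, and it is linear in their first derivatives. So $\|\mathcal E(0)\|_{C^{1,1/2}}\le\ell r^{-\nu}$, and $\mathcal E-\mathcal M$ has Lipschitz constant at most $(\ell+b)r^{-\nu}$ on the ball of radius $b\le1$ in $C^{2,1/2}$. On this ball we also have $|\theta_\xi^i-\theta^i|\le br^{-\nu}$.

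We now fix one $\nu$ for which all these estimates hold, and choose an integer $N\ge\max\{100,20(4\nu+3)\}$. Then $\ell\le r^{4\nu+3}$. The contraction mapping principle, with $b=2\ell r^{-2\nu}$, gives for small $r$ a solution of
\begin{equation}\label{eqn:7.4}
\mathcal E(\xi)=(0,\,i\bar X^3dA),\qquad X\in\cN,\qquad\|\xi\|_{C^{2,1/2}}\le b .
\end{equation}
In particular, $|\theta^i_\xi-\theta^i|=O(r^3)$ pointwise, so $\theta^1_\xi$ is a real isomorphism.

\vskip 2mm
\noindent{\bf Completion of the proof of the Main Theorem}.

We first show that $X=0$. By \eqref{eqn:7.4}, $\theta^3_\xi=\mu\theta^1_\xi$ for a function $\mu$ with $\sup|\mu|=O(r)$. Since $X$ preserves $\omega$, the form $\iota_Xd\omega=3\Im\iota_X\Omega$ is exact. Let $X^i_\xi$ be the components of $X$ along $u_\xi$. Stokes' theorem and \eqref{eqn:7.4} give
$$
0=\frac1{d_r}\Im\int_{\Sigma_r}(X^3_\xi-\mu X^1_\xi)\,\theta^1_\xi\wedge\theta^2_\xi=\|X^3\|^2+O(r)|X|^2 .
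$$
Hence $X=0$ for small $r$, and $u_\xi$ is an almost complex immersion of the closed connected surface $\Sigma_r$. It is $J$-holomorphic for the induced complex structure, and so it is smooth in holomorphic coordinates.

In the original frame, $du_\xi=r\sum\alpha^ae_a+O(r^2)$ pointwise. Let $\phi$ be a continuous function on $\mathbb P(TM)$. By Proposition \ref{prop:5.1}(2),
$$
\frac1{r^2d_r}\int_{\Sigma_r}\phi\big(du_\xi(T\Sigma_r)\big)\,u_\xi^*\omega\longrightarrow
\int_\cP\int_\Sigma\phi\Big(\C\sum_a\alpha^ae_a\Big)\,\frac i2\sum_a\alpha^a\wedge\bar\alpha^a .
$$
The integrand on the right extends continuously by zero over the zeros of $\alpha$. The forms $\alpha^a$ depend only on $(z,x)$, and $SU(3)$ is transitive on complex lines. So the limit is $\int_{\mathbb P(TM)}\phi$, which proves (1). Taking $\phi=1$, we see that the area is $(1+o(1))r^2d_r$. The Euler characteristic is $\chi(\Sigma_r)=d_r\chi(\Sigma)$. Hence $-\chi/\operatorname{Area}\to\infty$.

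If $M$ is not simply connected, we carry out the construction in its universal cover, which is compact, and project to $M$. Both conclusions persist.

Finally, a non-constant $J$-holomorphic map of a closed connected Riemann surface factors through a simple one, and the non-injective points of a simple map can accumulate only at its critical points \cite[\S\S2.4--2.5]{M-S}. Our maps are immersions. So the simple maps $u_k:C_k\to M$ are immersions, they are injective outside finite sets, and the coverings $\Sigma_r\to C_k$ are unbranched. Such coverings change neither the averages in (1) nor the ratio $\chi/\operatorname{Area}$.

By (1), for each small $\e>0$ the minimal surfaces $u_k(C_k)$ eventually meet every ball of radius $\e$. The monotonicity formula, applied in about $\e^{-6}$ disjoint balls, then gives $\operatorname{Area}(C_k)\ge c\e^{-4}$. Thus the areas tend to infinity, and (2) follows. \qed

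\end{document}
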